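# Viscous vortex filaments of arbitrary shape at arbitrary Reynolds number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the three-dimensional Navier–Stokes equations with initial vorticity of circulation Γ concentrated on a smooth closed curve. Fontelos and Vega described the solution as a deformed Lamb–Oseen vortex moving by the binormal flow, provided Γ/ν is small. We remove the smallness assumption, compute the next term of the expansion, and obtain error bounds with explicit dependence on Γ/ν. For a real-analytic curve the description holds as long as $\sqrt{\nu t}\le c/(1+|\Gamma|/\nu)$. During this time the filament travels a number of core radii that tends to infinity with the Reynolds number. No symmetry is assumed.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and let $\gamma_0:\mathbb T\to\mathbb R^3$ be a smooth embedding parametrized by arclength. Any smooth closed embedded curve has this form after rescaling. We study

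$$\partial_t\omega+\operatorname{curl}(\omega\times u)=\nu\Delta\omega,\qquad u=\frac1{4\pi}\int\omega(x')\times\frac{x-x'}{|x-x'|^3}\,dx',\qquad \omega(0)=\Gamma\delta_{\gamma_0},\tag{1}$$

where $\langle\delta_{\gamma_0},\varphi\rangle=\int_{\gamma_0}\varphi\cdot dx$ and $\Gamma\neq0$. Throughout,

$$\alpha=\Gamma/\nu,\qquad R=1+|\alpha|,\qquad \varepsilon=\sqrt{\nu t},\qquad L=\log(1/\varepsilon).$$

### 1.1 Known results

Giga and Miyakawa [GM] solved (1) for small $|\alpha|$. Bedrossian, Germain and Harrop-Griffiths [BGH] proved local well-posedness for every $\alpha$, near a Lamb–Oseen vortex placed on the *initial* curve. Their theorem does not describe the motion of the filament, and its lifespan is not quantified in $\alpha$.

For small $|\alpha|$, Fontelos and Vega [FV] gave a two-term expansion of $\omega$ around a curve moving by the binormal flow. Their remainder satisfies

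$$\|\tilde\omega(t)\|_{L^2}^2+\nu\int_0^t\|\nabla\tilde\omega\|_{L^2}^2\le C\Gamma^2\varepsilon^2L^2.\tag{2}$$

Fontelos, Ispizua and Vega [FIV] treated open curves and obtained a pointwise remainder $O(\varepsilon^{-1})$ after the leading term, again for small $|\alpha|$.

At large $|\alpha|$, Gallay and Šverák [GS] justified the motion law when $\gamma_0$ is a circle, within the axisymmetric class. They also observe that in the regime of [FV] the filament appears to move by less than its own thickness. For general curves at large $|\alpha|$ there are formal asymptotics [CT] and, for the Euler equations, a conditional result [JS].

### 1.2 Statement

For an embedded closed curve $\gamma$ put $\ell=|\gamma'|$, $e_3=\gamma'/\ell$, $k=e_3'/\ell$ and $J=e_3\times$. Thus $Jk$ is the curvature times the binormal. Define

$$\mathcal V_\varepsilon[\gamma]=\frac{L+c_*}{4\pi}Jk+v^*,\qquad c_*=\frac{\gamma_E-1-\log2}{2},$$

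$$v^*(s)=\frac1{4\pi}\lim_{a\to0}\Big(\int_{\operatorname{arc}(s,s')>a}\gamma'(s')\times\frac{\gamma(s)-\gamma(s')}{|\gamma(s)-\gamma(s')|^3}\,ds'+Jk\log a\Big).$$

Here $\gamma_E$ is Euler's constant and arc is the distance along the curve. For a circle, $\Gamma\mathcal V_\varepsilon$ is the Kelvin–Saffman velocity [Sa].

Complete $e_3$ to a positive orthonormal frame $(e_1,e_2,e_3)$ and identify normal vectors with elements of $\mathbb R^2$. Then $J$ is the rotation by $\pi/2$. For $\xi\in\mathbb R^2$ let

$$G=\frac{e^{-|\xi|^2/4}}{4\pi},\qquad u^\zeta=\frac{J\xi}{2\pi|\xi|^2}*\zeta,\qquad g=u^G,$$

$$\mathcal L=\Delta+\tfrac12\xi\cdot\nabla+1,\qquad \Lambda\zeta=g\cdot\nabla\zeta+u^\zeta\cdot\nabla G,$$

$$b_k=\frac1{4\pi}\,G*\Big[\frac{(k\cdot\xi)J\xi}{|\xi|^2}-\big(\log|\xi|+c_*+1-\log2\big)Jk\Big].$$

The profiles $\zeta_1=\frac12(k\cdot\xi)G+\zeta_1'$ and $\zeta_2$ are defined by

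$$(\tfrac12-\mathcal L+\alpha\Lambda)\zeta_1'=-\alpha\operatorname{div}(Gb_k),\qquad (1-\mathcal L+\alpha\Lambda)\zeta_2=\frac{3\alpha}{16\pi}(k\cdot\xi)(Jk\cdot\xi)G.\tag{3}$$

By Lemma 4 they are smooth and have Gaussian decay, uniformly in $\alpha$. Fix a smooth $\chi_0:[0,\infty)\to[0,1]$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Put $\chi(\xi)=\chi_0(\varepsilon^{1/2}|\xi|)$.

**Theorem 1.** There is a constant $C$ depending only on $\gamma_0$, and for every $\alpha\ne0$ there is $\varepsilon_*=\varepsilon_*(\gamma_0,\alpha)>0$, with the following properties. On $0<t\le T=\varepsilon_*^2/\nu$, problem (1) has a smooth solution, which attains its initial value in the sense of distributions. There are embedded curves $\gamma(t)$, with $\gamma(0)=\gamma_0$, such that:

**(a)** The curves obey
$$\sup_s\big|\partial_t\gamma-\Gamma\,\mathcal V_\varepsilon[\gamma]\big|\le C|\Gamma|\,\alpha^2\varepsilon^4L^3 .$$

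**(b)** In the coordinates $x=\gamma(t,s)+\varepsilon(\xi_1e_1+\xi_2e_2)$,
$$\omega=\frac{\Gamma}{\varepsilon^2}\,\chi\,\big(G+\varepsilon\zeta_1+\varepsilon^2L\,\zeta_2\big)e_3+\tilde\omega,\tag{4}$$
where the first term is extended by zero and
$$\|\tilde\omega(t)\|_{L^2(\mathbb R^3)}^2+\nu\int_0^t\|\nabla\tilde\omega\|_{L^2(\mathbb R^3)}^2\le C\,\Gamma^2R^3\varepsilon^2.\tag{5}$$

**(c)** For fixed $\Gamma,\nu$ and every $a>0$, $\|\tilde\omega(t)\|_{L^\infty}=O(\varepsilon^{-a})$ as $t\to0$.

**(d)** If $\gamma_0$ is of Gevrey class $\varsigma\ge1$, one can take $\varepsilon_*=cR^{-\varsigma}$ with $c=c(\gamma_0,\varsigma)>0$. In particular, $\varepsilon_*=c/R$ for real-analytic curves.

**Corollary 2.** Let $\gamma_0$ be real-analytic, let $\sqrt{\nu T}=c/R$, and let $\omega_{LO}=\Gamma\varepsilon^{-2}\chi Ge_3$ be the Lamb–Oseen tube around $\gamma(t)$. As $\alpha\to+\infty$,

$$\sup_{0<t\le T}\frac{\|\omega-\omega_{LO}\|_{L^2}}{\|\omega_{LO}\|_{L^2}}=O(\alpha^{-1/2}),\qquad \frac{\gamma(T)-\gamma_0}{\sqrt{\nu T}}=\frac{c\log\alpha}{4\pi}\,\gamma_0'\times\gamma_0''+O(1).$$

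To my knowledge, this is the first unconditional result in which a Navier–Stokes filament without symmetry is followed through arbitrarily many core radii.

The theorem also sharpens [FV] for small $\alpha$. Since $\zeta_2\neq0$ wherever $k\neq0$, it shows that the logarithm in (2) is sharp for a two-term expansion, and it identifies the term responsible. The reference curve of [FV] omits the non-logarithmic part of $\mathcal V_\varepsilon$. For fixed $\alpha$ this shifts the curve by $O(t)$, which at this order only adds multiples of $\partial_iG$ to $\zeta_1'$.

The result has the following limits.

- It does not prove the local induction conjecture. The displacement in Corollary 2 is large compared with the core, but small compared with the curve.
- For circles, [GS] reaches much longer times.
- We assume $\gamma_0\in C^\infty$, whereas [FV] is stated for $C^3$ curves.
- Like the main theorem of [FV], Theorem 1 is an existence statement.

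### 1.3 Method

A direct energy estimate loses a factor $(t/t')^{C|\alpha|}$ between times $t'$ and $t$. As in [Gr], such a loss can be beaten by an approximate solution of very high order. Here the order must grow with $|\alpha|$. We obtain it by solving the equation exactly for all axial wavelengths longer than the core radius.

The unknowns are the axial vorticity and a localized substitute for the axial velocity. In these unknowns the terms of size $\alpha$ are skew-symmetric in the Gaussian space of [GW]. The other terms are either small or of size $\alpha\varepsilon|\partial_s|$. The latter are absorbed by a decreasing Fourier weight, in the spirit of [LO]. The same weight makes the short waves negligible.

Perturbing from two-dimensional operators, frequency by frequency, follows [BGH]. The construction of the profiles follows [Ga, GS].

## 2. The equation in moving coordinates

Rescaling $t$ and $u$, we assume $\nu=1$. Then $\Gamma=\alpha$ and $\varepsilon=\sqrt t$. Put $\tau=\log t$. We always assume $R\varepsilon\le c_0$, with $c_0=c_0(\gamma_0)$ small. Constants in $\lesssim$ depend only on $\gamma_0$ unless stated otherwise.

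A family of functions of $s\in\mathbb T$ is called *bounded* if each derivative is uniformly bounded. For (d) we require instead $|\partial_s^mf|\le C^{m+1}m!^\varsigma$ with a common $C$. In Sections 2–5, **$f=O(a)$ means that $f/a$ stays in a bounded family as all other parameters, including $t$ and $\alpha$, vary.** Bounded families are stable under products, $\partial_s$, translations and averages. They are also stable under composition with functions that are analytic near the closure of their range.

### 2.1 The curve

For $|\sigma|\le\pi$, the integrand of $v^*$ at $s'=s+\sigma$ equals $a(s,\sigma)/|\sigma|$, where

$$a(s,\sigma)=\frac{\gamma'(s+\sigma)\times\int_0^1\theta\gamma''(s+\theta\sigma)\,d\theta}{\big|\int_0^1\gamma'(s+\theta\sigma)\,d\theta\big|^3},\qquad a(s,0)=\tfrac12Jk.$$

Hence

$$4\pi v^*=\int_{-\pi}^{\pi}\frac{a(s,\sigma)-a(s,0)}{|\sigma|}\,d\sigma+Jk\log(\pi\ell).\tag{6}$$

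Consider bounded families of curves that are $C^1$-close to $\gamma_0$. By (6), $\mathcal V_\varepsilon[\gamma]=O(L)$. Moreover, $\gamma-\bar\gamma=O(\rho)$ implies $\mathcal V_\varepsilon[\gamma]-\mathcal V_\varepsilon[\bar\gamma]=O(L\rho)$. We take for $\gamma$ the second Picard iterate:

$$\gamma^{(1)}(t)=\gamma_0+\alpha\int_0^t\mathcal V_{\sqrt{t'}}[\gamma_0]\,dt',\qquad \gamma(t)=\gamma_0+\alpha\int_0^t\mathcal V_{\sqrt{t'}}[\gamma^{(1)}(t')]\,dt'.$$

Then $\gamma^{(1)}-\gamma_0=O(|\alpha|\varepsilon^2L)$ and $\gamma-\gamma^{(1)}=O(\alpha^2\varepsilon^4L^2)$. Consequently

$$\partial_t\gamma=\alpha\big(\mathcal V_\varepsilon[\gamma]+O(\alpha^2\varepsilon^4L^3)\big),\qquad \gamma-\gamma_0=\alpha\varepsilon^2\Big(\frac L{4\pi}\gamma_0'\times\gamma_0''+O(1)\Big).\tag{7}$$

This proves (a). Note that $\alpha^2\varepsilon^4L^3\lesssim\varepsilon$. Since $e_3\cdot\partial_s(Jk)=0$, we have $\partial_t\ell=e_3\cdot\partial_s\partial_t\gamma=O(|\alpha|)$, with no logarithm. Thus

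$$\ell=1+O(\varepsilon).\tag{8}$$

Choose a constant vector $a_0$ that is nowhere parallel to $\gamma_0'$. Put $e_1=a_0\times e_3/|a_0\times e_3|$, $e_2=e_3\times e_1$ and $\vartheta=e_2\cdot\partial_se_1$. Then $e_i,k,\vartheta$ are $O(1)$, and their $t$-derivatives are $O(|\alpha|L)$.

### 2.2 The equation

Let $X(y,s)=\gamma(s)+y_1e_1+y_2e_2$, with $y=\varepsilon\xi$. Let $M$ be the matrix with columns $e_1,e_2,\partial_sX$. In the frame $(e_i)$,

$$M=\begin{pmatrix}I&\vartheta Jy\\0&j\end{pmatrix},\qquad j=\det M=\ell(1-k\cdot y).$$

Put $Q=j^{-1}M^TM$ and define $\Omega,U,B$ by

$$\omega\circ X=\frac{\alpha}{\varepsilon^2}\,j^{-1}M\Omega,\qquad u\circ X=\frac\alpha\varepsilon MU,\qquad MB=\frac\varepsilon\alpha\big(\partial_t\gamma+y_1\partial_te_1+y_2\partial_te_2\big).\tag{9}$$

We write fields on $\mathbb R^2\times\mathbb T$ as $a=(a^h,a^3)$ and identify $a^h$ with $(a^h,0)$. On such fields, $\nabla$, $\Delta$, $\operatorname{div}$ and $\operatorname{rot}a=\partial_1a_2-\partial_2a_1$ act in $\xi$ only. The operator curl uses $\partial_3=\varepsilon\partial_s$. Thus

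$$\operatorname{curl}a=\big(J(\partial_3a^h-\nabla a^3),\ \operatorname{rot}a^h\big),\qquad (\eta,\zeta)\times a=\big(\zeta Ja^h-a^3J\eta,\ J\eta\cdot a^h\big).$$

Regard $\omega$ as a closed 2-form and pull (1) back by $(\xi,s)\mapsto X(\varepsilon\xi,s)$. This gives

$$\partial_\tau\Omega-\tfrac12\Omega^h+\operatorname{curl}\big[\Omega\times\big(\alpha(U-B)-\tfrac12\xi\big)+Q\operatorname{curl}(Q\Omega)\big]=0.$$

Here $\alpha B+\frac12\xi$ is the velocity of the coordinates. The term $-\frac12\Omega^h$ comes from the factor $\varepsilon^{-1}$ in the components of the 2-form that contain $ds$. Put

$$\mathcal H=\partial_\tau-\mathcal L-\partial_3^2,\qquad \mathcal Q\Omega=Q\operatorname{curl}(Q\Omega)-\operatorname{curl}\Omega.$$

Since $\operatorname{div}\Omega^h+\partial_3\Omega^3=0$, the equation becomes

$$\mathcal H\Omega+\operatorname{curl}[\alpha\Omega\times(U-B)+\mathcal Q\Omega]=0.$$

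We will use the identity $\mathcal H\operatorname{curl}=\operatorname{curl}(\mathcal H+\frac12)$.

Let $X',M'$ denote $X,M$ evaluated at $(y',s')=(\varepsilon\xi',s+\sigma)$, and put $h=y-y'$. For $\Omega$ supported in $\operatorname{supp}\chi$, the Biot–Savart law is

$$U[\Omega](\xi,s)=\varepsilon\int_{\mathbb R^2}\!\int_{\mathbb R}\mathsf K\,\Omega(\xi',s+\sigma)\,d\sigma\,d\xi',\qquad \mathsf Ka=\frac{\mathbf 1_{|\sigma|\le\pi}}{4\pi}M^{-1}\frac{M'a\times(X-X')}{|X-X'|^3}.$$

Let $S$ be the straight Biot–Savart operator. It is given by the same formula with the kernel $\mathsf K^0a=a\times(h,-\sigma)/(4\pi(|h|^2+\sigma^2)^{3/2})$. We extend the equation to all of $\mathbb R^2\times\mathbb T$ by setting

$$\mathcal C[\Omega]=\chi\,(U-S)[\chi\Omega],\qquad E(\Omega)=\alpha\,\Omega\times\big(S[\Omega]+\mathcal C[\Omega]-\chi B\big)+\chi\mathcal Q\Omega,$$

$$\mathcal N(\Omega)=\mathcal H\Omega+\operatorname{curl}E(\Omega).$$

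If $\Omega$ is divergence-free and supported in the interior of $\{\chi=1\}$, the residual of the corresponding $\omega$ in (1) is exactly $\alpha\varepsilon^{-4}j^{-1}M\mathcal N(\Omega)$.

## 3. Function spaces

### 3.1 The axial weight

Let $N=KR$, where $K\ge1$ is a large constant. For $\varepsilon\le\varepsilon_*$ and $f=\sum f_ne^{ins}$, put

$$\Theta(n)=\langle n\rangle^{12}\Big(\frac{1+3\varepsilon_*|n|}{1+\varepsilon|n|}\Big)^N,\qquad |f|_\Theta^2=\sum_n\Theta(n)^2|f_n|^2.$$

The logarithm of the fraction is increasing and concave in $|n|$ and vanishes at $0$, so it is subadditive. Hence $|f_1f_2|_\Theta\le C|f_1|_\Theta|f_2|_\Theta$ with an absolute constant. Also,

$$-\partial_\tau\log\Theta(n)=\frac N2\,\frac{\varepsilon|n|}{1+\varepsilon|n|}.\tag{10}$$

**Lemma 3.** For each bounded family there are a constant $C$, independent of $N$, and numbers $\varepsilon_N>0$ such that $|f|_\Theta\le C$ on the family whenever $\varepsilon_*\le\varepsilon_N$. In the Gevrey case one can take $\varepsilon_N=cN^{-\varsigma}$.

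*Proof.* The sequence $\phi(n)=\sup_f|f_n|$ decreases rapidly, and $\Theta(n)\le\langle n\rangle^{12}(1+3\varepsilon_*|n|)^N$. Dominated convergence as $\varepsilon_*\to0$ gives the first claim. In the Gevrey case $\phi(n)\le Ce^{-c|n|^{1/\varsigma}}$, and we use $\log(1+x)\le\varsigma x^{1/\varsigma}$. ∎

Only finitely many bounded families occur below, and none depends on $N$ or $\varepsilon_*$. We apply Lemma 3 to their union and require

$$\varepsilon_*\le\varepsilon_N,\qquad N\varepsilon_*\le c_1,\tag{11}$$

where $c_1\le\min(c_0,1/30)$ is small. Then $f=O(a)$ implies $|f|_\Theta\lesssim a$. Implicit constants do not depend on $K$ or $c_1$. These two constants will be chosen depending only on $\gamma_0$, so (11) accounts for part (d).

### 3.2 Gaussian spaces

Let $Y=L^2(\mathbb R^2,G^{-1}d\xi)$. The adjoint of $\partial_i$ in $Y$ is $\partial_i^*=-\partial_i-\xi_i/2$, and

$$A:=1-\mathcal L=\sum_i\partial_i^*\partial_i,\qquad -\mathcal L=\sum_i\partial_i\partial_i^*.$$

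The operator $A$ is conjugate to a harmonic oscillator. We have $A\ge1$, and $A\ge\frac32$ on functions of mean zero. Put $\|f\|_{Y^m}=\|A^{m/2}f\|_Y$. Both $\partial_i$ and $\xi_i$ map $Y^{m+1}$ to $Y^m$. Bounds on $f$ in every $Y^m$ are equivalent to Schwartz bounds on $G^{-1/2}f$.

For functions on $\mathbb R^2\times\mathbb T$ put $\|f\|_m^2=\sum_n\Theta(n)^2\|f_n\|_{Y^m}^2$. Let $\|f\|_{L^p_\Theta}$ be the $L^p(\mathbb R^2)$ norm of $|f(\xi,\cdot)|_\Theta$. Ladyzhenskaya's inequality and duality give

$$\begin{aligned}&\|G^{-1/2}f\|_{L^4_\Theta}\lesssim\|f\|_0^{1/2}\|f\|_1^{1/2},&&\|\langle\xi\rangle f\|_0\lesssim\|f\|_1,\\ &\|f\|_{-1}\lesssim\|G^{-1/2}f\|_{L^{4/3}_\Theta},&&\|f\|_{-1}\lesssim\|\langle\xi\rangle^{-1}f\|_0.\end{aligned}\tag{12}$$

We also use that convolution with $|\xi|^{-1}$ maps $L^{4/3}(\mathbb R^2)$ to $L^4(\mathbb R^2)$.

We need the following known facts about $\Lambda$; see [GW], [Ma], and [DG, Proposition 2.6], which builds on [Ga].

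- $\Lambda$ is skew-symmetric in $Y$. So is $g\cdot\nabla$.
- $\ker\Lambda$ is spanned by the radial functions and $\partial_1G,\partial_2G$.
- Let $\mathcal Z$ be the set of $f\perp\ker\Lambda$ such that $f/G$ is smooth and all its derivatives grow at most polynomially. For $f\in\mathcal Z$ there is a unique $\Lambda^{-1}f\in\mathcal Z$.

Note that $\mathcal L$ preserves $\mathcal Z$.

**Lemma 4.** Equations (3) have unique solutions in $Y^1$. They have mean zero and are respectively linear and quadratic in $k$. Their coefficients are bounded in every $Y^m$, uniformly in $\alpha$. Moreover $|\zeta_1'|\lesssim|\alpha|(|\xi|+|\xi|^2)G$.

*Proof.* Both equations have the form $(a-\mathcal L+\alpha\Lambda)\phi=\alpha f$ with $a>0$. We first check that $f\in\mathcal Z$. In the second equation $f$ has angular frequency two. In the first it has angular frequency one, and we need $\int Gb_k=0$. The density $G*G=e^{-|\xi|^2/8}/8\pi$ gives $\log|\xi|$ the mean $\frac12(\log8-\gamma_E)$. Hence

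$$4\pi\int Gb_k=\Big(\tfrac12-\tfrac12(\log8-\gamma_E)-c_*-1+\log2\Big)Jk=0.$$

By skew-symmetry and the Lax–Milgram lemma, $\mathcal R=(a-\mathcal L+\alpha\Lambda)^{-1}$ maps $Y$ to $Y^1$ uniformly in $\alpha$. Since $\Lambda$ maps $Y^{m+1}$ to $Y^m$, induction gives $\|\mathcal Rf\|_{Y^m}\le C_mR^m\|f\|_{Y^m}$. This suffices for $|\alpha|\le1$. For $|\alpha|>1$, put $\phi_0=\Lambda^{-1}f$ and $\phi_{i+1}=-\Lambda^{-1}(a-\mathcal L)\phi_i$. Then

$$\phi=\sum_{i=0}^m\alpha^{-i}\phi_i-\alpha^{-m}\mathcal R(a-\mathcal L)\phi_m$$

is bounded in $Y^m$. Integrating the equation gives $\int\phi=0$.

For the last bound, write $\zeta_1'=G\operatorname{Re}(\psi(r)e^{i\theta})$ in polar coordinates and move $\alpha u^{\zeta_1'}\cdot\nabla G$ to the right-hand side. The term $\alpha g\cdot\nabla$ acts on $\psi$ as a purely imaginary potential. Kato's inequality therefore gives $\mathsf H|\psi|\le C|\alpha|r\langle r\rangle$, where

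$$\mathsf H=-\partial_r^2-r^{-1}\partial_r+r^{-2}+\tfrac r2\partial_r+\tfrac12.$$

Since $\mathsf H(r\langle r\rangle+4r)\ge r\langle r\rangle$, the weak maximum principle in $L^2(Gr\,dr)$ gives the bound. ∎

### 3.3 Localized potentials

For a function $\zeta$ of mean zero and a planar field $a$, define

$$\mathcal M\zeta=J(\partial_1^*,\partial_2^*)(-\mathcal L)^{-1}\zeta,\qquad \Pi a=A^{-1}\sum_i\partial_i^*a_i.$$

Both operators map $Y^m$ to $Y^{m+1}$. They satisfy $\operatorname{rot}\mathcal M\zeta=\zeta$, $\Pi\nabla\phi=\phi$ and $(\mathcal L-\frac12)\mathcal M=\mathcal M\mathcal L$. Moreover,

$$a=\mathcal M\operatorname{rot}a+\nabla\Pi a.\tag{13}$$

Indeed, the difference $q$ of the two sides has $\operatorname{rot}q=0$ and $\sum_i\partial_i^*q_i=0$. Applying $\nabla$ to the second identity gives $(A-\frac12)q=0$, so $q=0$.

For a pair $Z=(\zeta,w)$ with $\int\zeta\,d\xi=0$, and for a field $F$, put

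$$\mathcal WZ=\operatorname{curl}(\mathcal M\zeta,w),\qquad \mathcal TF=(\operatorname{rot}F^h,\ F^3-\partial_3\Pi F^h).$$

Thus $\mathcal WZ=(\eta,\zeta)$ with $J\eta=\nabla w-\partial_3\mathcal M\zeta$. The identities above give

$$\operatorname{curl}F=\mathcal W\mathcal TF,\qquad \mathcal T(\nabla\phi,\partial_3\phi)=0,\qquad \mathcal H\mathcal WZ=\mathcal W\big(\mathcal H\zeta,(\mathcal H+\tfrac12)w\big).\tag{14}$$

## 4. The Biot–Savart law

**Lemma 5.** Write $S[\mathcal WZ]=(u^\zeta,w)+r$. For each Fourier mode, with $\mu=\varepsilon n$,

$$\|r_n\|_{L^4}+\|\nabla r_n\|_{L^2}\lesssim|\mu|\,\|Z_n\|_Y.$$

The same bound holds for $\|r_n\|_{L^\infty}$ if $w=0$, and for $\|r_n^3\|_{L^\infty}$ if $|\mu|\le1$.

*Proof.* The field $S[\mathcal WZ]$ is the Leray projection of $(m,w)$, where $m=\mathcal M\zeta$. Take the Fourier transform in $\xi$, with dual variable $p$. Then

$$\hat r^h=\frac{\mu^2}{|p|^2+\mu^2}\frac{p\,(p\cdot\hat m)}{|p|^2}-\frac{\mu p\,\hat w}{|p|^2+\mu^2},\qquad \hat r^3=-\frac{\mu\,(p\cdot\hat m+\mu\hat w)}{|p|^2+\mu^2}.$$

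So $|\hat r|\lesssim|\mu||p|^{-1}(|\hat m|+|\hat w|)$. The functions $\hat m,\hat w$ are bounded in $L^2\cap L^\infty$ by $C\|Z_n\|_Y$. This bounds $\hat r$ in $L^{4/3}$ and $p\hat r$ in $L^2$, which gives the first claim.

For the $L^\infty$ bounds we estimate the transforms in $L^1$. We use $\langle p\rangle\hat m\in L^2$ and, when $|\mu|\le1$, the inequality $\mu^2/(|p|^2+\mu^2)\lesssim|\mu|/(|p|\langle p\rangle)$. ∎

For the curved kernel, let $|y|,|y'|\le3\varepsilon^{1/2}$ and put

$$d=(|h|^2+\sigma^2)^{1/2},\qquad z=(y,y',\sigma),\qquad \lambda=\varepsilon+|y|+|y'|.$$

We have $X-X'=h-\sigma\int_0^1\partial_sX(y',s+\theta\sigma)\,d\theta$. For a small fixed $\sigma_0$, the kernel therefore has the following structure.

> **(K)** For $|\sigma|\le\sigma_0$, it is a function of $(h,\sigma;z)$ that is homogeneous of degree $-2$ in the first group of variables. Its derivatives of any fixed order are $O(1)$ on $\{d=1\}$. For $\sigma_0\le|\sigma|\le\pi$, the kernel and its derivatives are $O(1)$, because the curve is embedded.

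**Lemma 6.** Both $|S[\Omega](\xi)|_\Theta$ and $|\mathcal C[\Omega](\xi)|_\Theta$ are $\lesssim\int|\xi-\xi'|^{-1}|\Omega(\xi')|_\Theta\,d\xi'$. The same holds with the $H^1(\mathbb T)$ norm in place of $|\cdot|_\Theta$. Moreover,

$$|\mathcal C[\Omega](\xi)|_\Theta\lesssim\varepsilon\chi\int\Big(\frac1{|\xi-\xi'|}+\log(2+|\xi|)\Big)\langle\xi'\rangle|\Omega(\xi')|_\Theta\,d\xi'+\varepsilon L\chi\,\Big|\int\chi\Omega\,d\xi'\Big|_\Theta.\tag{15}$$

*Proof.* Both kernels are $O(d^{-2})$, and $\varepsilon\int d^{-2}d\sigma=\pi/|\xi-\xi'|$. The norms are translation-invariant algebra norms, so the first claim follows.

Let $\mathsf K'=\mathsf K-\mathsf K^0$. The function in (K) reduces to $\mathsf K^0$ when $z=0$ and $\ell=1$. By (8), $\mathsf K'=O((\lambda+|\sigma|)d^{-2})$. For $|\sigma|\ge\lambda$ we also have $\nabla_{y,y'}\mathsf K'=O(\sigma^{-2})$.

Let $\mathsf D=\mathbf 1_{|\sigma|>\varepsilon}\mathsf K'|_{y=y'=0}$. Then $\int|\mathsf D|_\Theta\,d\sigma\lesssim L$. Since $\mathsf D$ does not depend on $\xi'$, it produces the last term of (15). Splitting at $|\sigma|=\lambda$, we get

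$$\int|\mathsf K'-\mathsf D|_\Theta\,d\sigma\lesssim\int_{|\sigma|<\lambda}\frac{\lambda\,d\sigma}{d^2}+\int_\varepsilon^\lambda\frac{d\sigma}\sigma+\int_\lambda^\infty\frac{\lambda\,d\sigma}{\sigma^2}\lesssim\frac\lambda{|h|}+\log\frac\lambda\varepsilon.$$

Finally, $\lambda/|h|\lesssim1+\langle\xi'\rangle/|\xi-\xi'|$ and $\lambda/\varepsilon=1+|\xi|+|\xi'|$. ∎

The Lamb–Oseen tube corresponds to

$$\Omega_0=(-\varepsilon\vartheta GJ\xi,\ G)=(0,G)+\operatorname{curl}(0,w_0),\qquad w_0=-2\varepsilon\vartheta G.$$

Indeed $j^{-1}M\Omega_0=Ge_3$. The product of $\Omega_0$ with any radial function of $\xi$ is divergence-free.

**Lemma 7.** There are $\beta,\beta'=O(1)$, independent of $\xi$, such that on $\operatorname{supp}\chi$

$$MU[\chi\Omega_0]=g+\varepsilon\big(\mathcal V_\varepsilon[\gamma]+b_k\big)+\varepsilon^2L\Big(\frac3{8\pi}(k\cdot\xi)Jk+\beta J\xi+(\beta'\cdot\xi)e_3\Big)+O(\varepsilon^2\langle\xi\rangle^2).$$

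*Proof.* The left-hand side equals

$$\frac\varepsilon{4\pi}\int(\chi G)(\xi')\int_{-\pi}^\pi\mathsf F\,d\sigma\,d\xi',\qquad \mathsf F=j(y',s')\,e_3(s')\times\frac{X-X'}{|X-X'|^3}.$$

The kernel $\mathsf F$ has the structure (K). Taylor expansion in $z$ gives $\mathsf F=\mathsf F_0+\mathsf F_1+\mathsf F_r$, with $\mathsf F_i$ homogeneous of degree $i-2$ in $(y,y',\sigma)$. The remainder satisfies

$$\mathsf F_r=O(|z|^2d^{-2}),\qquad \nabla^i_{y,y'}\mathsf F_r=O(|\sigma|^{-i})\quad\text{for }|\sigma|\ge|y|+|y'|,\ i\le2.\tag{16}$$

*The homogeneous terms.* We have $\gamma''=\ell^2k+\ell_se_3$. Up to terms of higher degree in $z$,

$$X-X'=h-\sigma\ell(1-k\cdot y')e_3-\sigma\vartheta Jy'-\tfrac12\sigma^2\gamma'',\qquad j(y',s')e_3(s')=\ell(1-k\cdot y')e_3+\sigma\gamma''.$$

Put $p=\ell\sigma$ and $D^2=|h|^2+p^2$. The part of $(\mathsf F_0+\mathsf F_1)\,d\sigma$ that is even in $\sigma$ is

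$$\Big[\frac{(1-k\cdot y')Jh}{D^3}+\frac{p^2Jk}{2D^3}+\frac{3p^2\,k\cdot(y+y')\,Jh}{2D^5}\Big]dp.$$

Over $|p|<\pi\ell$ we have

$$\int\frac{dp}{D^3}=\frac2{|h|^2}+O(1),\qquad \int\frac{p^2dp}{D^5}=\frac2{3|h|^2}+O(1),\qquad \int\frac{p^2dp}{D^3}=2\log\frac{2\pi\ell}{|h|}-2+O(|h|^2).$$

Therefore

$$\int_{-\pi}^\pi(\mathsf F_0+\mathsf F_1)\,d\sigma=\frac{2Jh}{|h|^2}+\frac{(k\cdot h)Jh}{|h|^2}+\Big(\log\frac{2\pi\ell}{|h|}-1\Big)Jk+O(|h|).\tag{17}$$

*The remainder.* Expand $\mathsf F_r$ to first order in $(y,y')$ on $|\sigma|>\lambda$, and use (16). We obtain

$$\int_{-\pi}^\pi\mathsf F_r\,d\sigma=\int_{-\pi}^\pi\mathsf F_r(0,0,\sigma)\,d\sigma+\int_{\varepsilon<|\sigma|<\pi}(y\cdot\nabla_y+y'\cdot\nabla_{y'})\mathsf F_r(0,0,\sigma)\,d\sigma+O\Big(\frac{\lambda^2}{|h|}+\frac{\lambda^2}\varepsilon\Big).$$

The two errors account for the region $|\sigma|<\lambda$, the Taylor remainder, and the extension of the linear term to $|\sigma|>\varepsilon$. By (6), the first integral is $4\pi v^*-Jk\log(\pi\ell)$. The term linear in $y'$ vanishes on integration against $\chi G$.

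For the term linear in $y$, put $q=\gamma(s')-\gamma(s)$. Then

$$y\cdot\nabla_y\mathsf F(0,0,\sigma)=\frac{\gamma'(s')\times y}{|q|^3}+3\,\frac{q\cdot y}{|q|^2}\,\mathsf F(0,0,\sigma)=\frac{\gamma'(s')\times y}{|q|^3}+\frac{3(k\cdot y)Jk}{4|\sigma|}+O(|y|).$$

The normal part of $\gamma'(s')\times y$ is a scalar multiple of $Jy$. Passing from $\mathsf F$ to $\mathsf F_r$ removes exactly the terms of orders $|\sigma|^{-3}$ and $|\sigma|^{-2}$, all of which come from the first fraction. The integral over $\varepsilon<|\sigma|<\pi$ is thus

$$L\big(\tfrac32(k\cdot y)Jk+4\pi\beta Jy+4\pi(\beta'\cdot y)e_3\big)+O(|y|),\qquad \beta,\beta'=O(1).$$

Add (17) and integrate against $\frac\varepsilon{4\pi}\chi G$. The errors contribute $O(\varepsilon^2\langle\xi\rangle^2)$. Removing $\chi$ from the explicit terms costs an exponentially small amount. ∎

## 5. The approximate solution

Put

$$\zeta^a=\varepsilon\zeta_1+\varepsilon^2L\zeta_2,\qquad W^a=\mathcal W(\zeta^a,0),\qquad \Omega^a=\Omega_0+W^a,\qquad b=(S+\mathcal C)[\Omega^a]-\chi B-g.$$

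**Proposition 8.** We have $|b^h|_\Theta\lesssim\varepsilon\langle\xi\rangle$ and $|b^3|_\Theta\lesssim\varepsilon$. Moreover, $\mathcal N(\Omega^a)=\operatorname{curl}E^a$ with $\|E^a\|_0\lesssim R\varepsilon^2$.

*Proof.* We decompose

$$b=\chi\big(U[\chi\Omega_0]-B-g\big)+(1-\chi)\big(S[\Omega_0]-g\big)+\chi S[(1-\chi)\Omega_0]+(S+\mathcal C)[W^a].$$

By (7) and the orthonormality of the frame,

$$MB=\varepsilon\mathcal V_\varepsilon[\gamma]+\varepsilon^2L\big(\beta J\xi+(\beta'\cdot\xi)e_3\big)+O(\varepsilon^2),$$

with new coefficients $\beta,\beta'=O(1)$. Subtract this from Lemma 7. On $\operatorname{supp}\chi$, the $e_3$-component of the difference is $O(\varepsilon)$. Applying $M^{-1}$ therefore changes the normal component by $O(\varepsilon^2\langle\xi\rangle)$.

By Lemma 6, the second term of $b$ is $\lesssim\varepsilon$, and it is supported where $\varepsilon|\xi|^2\ge1$. The third term is exponentially small. By Lemmas 5 and 6 and $\int\zeta^a=0$, the fourth term is $u^{\zeta^a}$ up to an error $\lesssim\varepsilon^2(1+\chi\langle\xi\rangle)$. This gives the bounds on $b$. It also gives, for some $\beta=O(1)$,

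$$\Big|b^h-u^{\zeta^a}-\varepsilon b_k-\varepsilon^2L\Big(\frac3{8\pi}(k\cdot\xi)Jk+\beta J\xi\Big)\Big|_\Theta\lesssim\varepsilon^2\langle\xi\rangle^3.\tag{18}$$

Next, $\mathcal N(\Omega^a)=\operatorname{curl}\hat E$, where $\hat E=(\mathcal H+\frac12)(\mathcal M\zeta^a,w_0)+E(\Omega^a)$. Write $\approx$ for equality up to terms with $\|\cdot\|_0\lesssim R\varepsilon^2$. Since $\partial_\tau k$ and $\partial_\tau\vartheta$ are $O(|\alpha|\varepsilon^2L)$, Lemma 4 gives

$$(\mathcal H+\tfrac12)(\mathcal M\zeta^a,w_0)\approx\big(\varepsilon\mathcal M(\tfrac12-\mathcal L)\zeta_1+\varepsilon^2L\,\mathcal M(1-\mathcal L)\zeta_2,\ w_0\big).$$

For the viscous term, $Q-I=O(\varepsilon\langle\xi\rangle)$ and $\nabla Q=O(\varepsilon)$, so $\chi\mathcal QW^a\approx0$. Also $Q\Omega_0=(0,jG)$. Hence

$$Q\operatorname{curl}(Q\Omega_0)=-j^{-1}\big(J\nabla(jG),\ \varepsilon\vartheta\,\xi\cdot\nabla(jG)\big),\qquad \operatorname{curl}\Omega_0=(\partial_3\nabla w_0-J\nabla G,\ -\Delta w_0).$$

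Using $\mathcal Lw_0=0$, we get $\chi\mathcal Q\Omega^a\approx(\varepsilon GJk,-w_0)$.

For the inertial term, $\xi\cdot g=0$ and the bounds on $b$ give

$$\alpha\,\Omega^a\times(g+b)\approx\alpha\big(J(Gg+\zeta^ag+Gb^h),\ 0\big).$$

The third components cancel. By (18), $\hat E\approx(\alpha GJg+\varepsilon E_1+\varepsilon^2LE_2,\,0)$, where

$$E_1=\mathcal M(\tfrac12-\mathcal L)\zeta_1+GJk+\alpha J\big(\zeta_1g+Gu^{\zeta_1}+Gb_k\big),$$

$$E_2=\mathcal M(1-\mathcal L)\zeta_2+\alpha J\Big(\zeta_2g+Gu^{\zeta_2}+\frac3{8\pi}G\,(k\cdot\xi)Jk+\beta GJ\xi\Big).$$

We have $\operatorname{rot}J=\operatorname{div}$ and $\frac12(k\cdot\xi)G=-k\cdot\nabla G$. Also $(\frac12-\mathcal L+\alpha\Lambda)\partial_iG=\partial_iG$. So (3) says exactly that $\operatorname{rot}E_1=\operatorname{rot}E_2=0$.

By (13), $(\varepsilon E_1+\varepsilon^2LE_2,0)$ has the same curl as $(0,-\varepsilon\partial_s\Pi(\varepsilon E_1+\varepsilon^2LE_2))$, which is $\approx0$. The field $(GJg,0)$ is curl-free. ∎

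## 6. The long-wave correction

Let $P$ be the projection onto the Fourier modes with $\varepsilon|n|\le1$. Put

$$F(Z)=E^a+E(\Omega^a+\mathcal WZ)-E(\Omega^a).$$

We solve the truncated system

$$\big(\mathcal H\zeta,(\mathcal H+\tfrac12)w\big)+P\mathcal TF(PZ)=0,\qquad -\infty<\tau\le\log T.\tag{19}$$

The norms are

$$\|Z\|_{(i)}^2=\|\zeta\|_i^2+\|w\|_i^2+N^{-1}\|w\|_{i+1}^2,$$

$$\mathcal E(Z)=\|Z\|_{(0)},\qquad \mathcal D(Z)^2=\|Z\|_{(1)}^2+N\big\||\partial_3|^{1/2}PZ\big\|_{(0)}^2.$$

**Proposition 9.** If $K$ is large and $c_1$ is small, then (19) has a solution with

$$\mathcal E(Z(\tau))^2+\int_{-\infty}^\tau\mathcal D(Z)^2\,d\tau'\lesssim R^2\varepsilon^4.\tag{20}$$

*Proof.* Let $\mathcal D^*$ be the norm dual to $\mathcal D$ for the scalar product of $\|\cdot\|_{(0)}$. For $f=Pf$, it is at most $\|f\|_{(-1)}$ and at most $N^{-1/2}\||\partial_3|^{-1/2}f\|_{(0)}$. In particular, for any field $F$,

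$$\mathcal D^*(P\mathcal TF)\lesssim\|F^h\|_0+\|F^3\|_{-1}+N^{-1/2}\|F^3\|_0\lesssim\|F\|_0.\tag{21}$$

**Step 1: the principal part.** Consider

$$\big(\mathcal H\zeta,(\mathcal H+\tfrac12)w\big)+\alpha P(\Lambda\zeta,\ g\cdot\nabla w)=f,\tag{22}$$

where the first component of $f$ has mean zero. Take the $(0)$-scalar product with $Z$.

On functions of mean zero, $-\mathcal L\ge A/3$. Also $\frac12-\mathcal L\ge A/2$ and $-\partial_3^2\ge0$. By (10), the time derivative of the weight supplies at least $\frac N4\||\partial_3|^{1/2}PZ\|_{(0)}^2$.

By skew-symmetry, the only surviving term containing $\alpha$ is the commutator of $\nabla$ with $g\cdot\nabla$ in $N^{-1}\|w\|_1^2=N^{-1}\|\nabla w\|_0^2$. It is $\lesssim|\alpha|N^{-1}\|w\|_1^2\le K^{-1}\mathcal D^2$. For large $K$ we obtain

$$\frac d{d\tau}\mathcal E^2+c\,\mathcal D^2\le C\,\mathcal D^*(f)^2.$$

Equation (22) can be solved mode by mode by Lions' theorem, with zero data at a time $\tau_0$. Letting $\tau_0\to-\infty$ gives a linear solution operator with

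$$\|Z\|_{\mathbb X}^2:=\sup_\tau\varepsilon^{-4}\Big(\mathcal E^2+\int_{-\infty}^\tau\mathcal D^2\Big)\lesssim\sup_\tau\varepsilon^{-4}\int_{-\infty}^\tau\mathcal D^*(f)^2.\tag{23}$$

In Steps 2–4 we take $Z=PZ$ and write $W=\mathcal WZ=(\eta,\zeta)$. Then

$$\|W\|_0\lesssim\min(\mathcal D,N^{1/2}\mathcal E),\qquad \|W\|_1\lesssim N^{1/2}\mathcal D,\qquad \Big|\int\chi W\,d\xi\Big|_\Theta\lesssim N^{-1/2}\mathcal D.\tag{24}$$

The last bound uses $\int W=(J\partial_3\int\mathcal M\zeta,0)$, $\|\partial_3\zeta\|_0\le N^{-1/2}\mathcal D$ and $|\int(1-\chi)W|_\Theta\lesssim\varepsilon\|W\|_0$. We split

$$F(Z)=E^a+\alpha F_1+F_2+\alpha\,W\times(S+\mathcal C)[W],$$

$$F_1=W\times g+(0,G)\times S[W],$$

$$F_2=\alpha W\times b+\alpha\big(\Omega^a-(0,G)\big)\times S[W]+\alpha\,\Omega^a\times\mathcal C[W]+\chi\mathcal QW.$$

**Step 2: the term $F_1$.** With $r$ as in Lemma 5,

$$\mathcal TF_1=(\Lambda\zeta,\ g\cdot\nabla w)+\Big(\operatorname{div}(Gr^h),\ -\partial_3\big[g\cdot\mathcal M\zeta+\Pi J(\zeta g+Gu^\zeta+Gr^h)\big]\Big).$$

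The first pair is already in (22). We use Lemma 5 and the smoothing by $\mathcal M$ and $\Pi$. In the $(0)$-norm, the $n$-th mode of the second pair is at most $C\varepsilon|n|$ times the $n$-th mode of $Z$. Its $\mathcal D^*$-norm is thus $\lesssim N^{-1}\mathcal D$. After multiplication by $\alpha$, it is $\lesssim K^{-1}\mathcal D$.

**Step 3: the term $F_2$.** By Proposition 8, (12) and (24),

$$\|\zeta Jb^h-b^3J\eta\|_0+\|J\eta\cdot b^h\|_{-1}+N^{-1/2}\|J\eta\cdot b^h\|_0\lesssim\varepsilon\big(\|\zeta\|_1+\|\eta\|_0+N^{-1/2}\|\eta\|_1\big)\lesssim\varepsilon\mathcal D.$$

By Lemma 5, $\|(\Omega^a-(0,G))\times S[W]\|_0\lesssim\varepsilon\mathcal D$. By (15) and (24),

$$\|\Omega^a\times\mathcal C[W]\|_0\lesssim(\varepsilon+\varepsilon LN^{-1/2})\mathcal D.$$

On $\operatorname{supp}\chi$, $Q-I$ and its first derivatives are $O(\varepsilon^{1/2})$. Hence

$$\|\chi\mathcal QW\|_0\lesssim\varepsilon^{1/2}\|W\|_1\lesssim(N\varepsilon)^{1/2}\mathcal D.$$

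Since $|\alpha|\le N$ and $\varepsilon^{1/2}L\lesssim1$, (21) gives $\mathcal D^*(P\mathcal TF_2)\lesssim c_1^{1/2}\mathcal D$.

**Step 4: the quadratic term.** Let $Z'=PZ'$ be a second pair, and denote the associated quantities by primes. We claim that

$$\mathcal D^*\Big(P\mathcal T\big(W\times(S+\mathcal C)[W']+W'\times(S+\mathcal C)[W]\big)\Big)\lesssim\mathcal D\mathcal E'+\mathcal D'\mathcal E.\tag{25}$$

By (15), (12) and (24),

$$\|W\times\mathcal C[W']\|_0\lesssim\big(\varepsilon\|W\|_1+\varepsilon L\|W\|_0\big)\|W'\|_0\lesssim(\varepsilon N+\varepsilon LN^{1/2})\mathcal D\mathcal E'\lesssim\mathcal D\mathcal E'.$$

Write $S[W']=(a',w'+r'^3)$. Lemma 5 and Minkowski's inequality give $\|a'\|_{L^4_\Theta}+\|r'^3\|_{L^\infty_\Theta}\lesssim\mathcal E'$. We have

$$W\times S[W']=\big(\zeta Ja'-r'^3J\eta+w'\partial_3\mathcal M\zeta-w'\nabla w,\ \ J\eta\cdot a'\big).$$

By (12), the first three horizontal terms are bounded in $\|\cdot\|_0$ by the right-hand side of (25). For the third component,

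$$\|J\eta\cdot a'\|_{-1}+N^{-1/2}\|J\eta\cdot a'\|_0\lesssim\big(\|\eta\|_0+N^{-1/2}\|\eta\|_1\big)\mathcal E'\lesssim\mathcal D\mathcal E'.$$

The remaining term and its symmetric counterpart add up to $(-\nabla(ww'),0)$. By (14), we may replace this field by $(0,\partial_3(ww'))$. Finally,

$$\|P\partial_3(ww')\|_0\le\|ww'\|_0\lesssim(\mathcal E\mathcal D\mathcal E'\mathcal D')^{1/2}.$$

This proves (25).

**Step 5: the fixed point.** By (23), Proposition 8 and Steps 2–4, equation (19) takes the form $Z=Z_0+\mathsf LZ+\mathsf B(Z,Z)$ in $\mathbb X$. Here $\mathsf L$ is linear, $\mathsf B$ is bilinear, and

$$\|Z_0\|_{\mathbb X}\lesssim R,\qquad \|\mathsf L\|\lesssim K^{-1}+c_1^{1/2},\qquad \|\mathsf B\|\lesssim|\alpha|\varepsilon_*^2\le c_1^2/R.$$

For $K$ large and $c_1$ small, the right-hand side is a contraction on a ball of radius $CR$. ∎

## 7. The exact solution

From now on $Z$ is the solution in Proposition 9 and $W=\mathcal WZ$. The quantities $\mathcal E,\mathcal D$ refer to $Z$.

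### 7.1 Localization

Let $\chi_1(\xi)=\chi(2\xi)$ and $m=(\mathcal M(\zeta^a+\zeta),w)$. Put

$$\Omega=\Omega^a+W=\Omega_0+\operatorname{curl}m,\qquad \Omega^c=\chi_1\Omega_0+\operatorname{curl}(\chi_1m).$$

The field $\Omega^c$ is divergence-free and supported in the interior of $\{\chi=1\}$. Let $\omega^c$ be the vorticity associated with it by (9), and let $u^c$ be its velocity. Let $\mathbb P$ be the Leray projection on $\mathbb R^3$, and put

$$\delta(t)=\varepsilon^{12}\Big(\frac{2\varepsilon}{3\varepsilon_*}\Big)^N.$$

**Lemma 10.** The residual $f=\partial_tu^c+\mathbb P(u^c\cdot\nabla u^c)-\Delta u^c$ satisfies

$$\|f\|_{L^2(\mathbb R^3)}\lesssim|\alpha|\varepsilon^{-6}\delta\,(1+\mathcal D).$$

*Proof.* Both truncations gain a factor $\delta$:

$$\Theta(n)\ge(\varepsilon|n|)^{12}/\delta\quad\text{if }\varepsilon|n|>1,\qquad \langle\xi\rangle G^{1/2}\lesssim\delta\quad\text{if }|\xi|\ge\varepsilon^{-1/2}.\tag{26}$$

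The first bound follows from the monotonicity of the fraction in $\Theta$. For the second, $\langle\xi\rangle G^{1/2}\lesssim\varepsilon^{12}e^{-1/(20\varepsilon)}$ in that region. By (11), $N\log(3\varepsilon_*/2\varepsilon)\le3N\varepsilon_*/2\varepsilon\le1/(20\varepsilon)$.

Write $F=F(PZ)$. By (14) and (19),

$$\mathcal N(\Omega^c)=\operatorname{curl}(1-P)F+\mathcal H(\Omega^c-\Omega)+\operatorname{curl}\big[E(\Omega^c)-E(\Omega^a+PW)\big].\tag{27}$$

We bound each term in the unweighted space $H^{-1}(\mathbb R^2\times\mathbb T)$. We use $R\le N\le\varepsilon^{-1}$ and $N^{1/2}\mathcal E\lesssim1$.

*First term.* By Lemma 6, (12) and (24),

$$\|F\|_0\lesssim R\varepsilon^2+R\|PW\|_1(1+\|PW\|_0)\lesssim\varepsilon^{-2}(1+\mathcal D).$$

By (26), $\|(1-P)F\|_{L^2}\lesssim\varepsilon^{-2}\delta(1+\mathcal D)$.

*Second term.* We have

$$\mathcal H(\Omega-\Omega^c)=\mathcal H\big((1-\chi_1)\Omega_0\big)+\operatorname{curl}\big[(1-\chi_1)(\mathcal H+\tfrac12)m-[\mathcal H,\chi_1]m\big].$$

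The commutator is a first-order operator in $\xi$ with bounded coefficients. We have $\|m\|_1\lesssim1+\mathcal D$, and (19) gives $\|(\mathcal H+\frac12)m\|_0\lesssim1+\|F\|_0$. All these terms are supported in $|\xi|\ge\varepsilon^{-1/2}$. So (26) gives the bound $\varepsilon^{-2}\delta(1+\mathcal D)$.

*Third term.* For $i=0,1$ put $[\Omega]_i=\|\langle\xi\rangle\Omega\|_{H^i(\mathbb R^2;H^1(\mathbb T))}$. Lemma 6 bounds $(S+\mathcal C)[\Omega]$ in $L^4(\mathbb R^2;H^1(\mathbb T))$ by $C[\Omega]_0$. Hence, for any two fields,

$$\|E(\Omega_1)-E(\Omega_2)\|_{L^2}\lesssim R\big([\Omega_1-\Omega_2]_1(1+[\Omega_1]_0)+[\Omega_2]_1[\Omega_1-\Omega_2]_0\big).$$

Both $\Omega^c$ and $\Omega^a+PW$ satisfy $[\,\cdot\,]_0\lesssim1$ and $[\,\cdot\,]_1\lesssim1+N^{1/2}\mathcal D$. Their difference is $(\Omega^c-\Omega)+(1-P)W$. By (26), it satisfies the same two bounds multiplied by $\varepsilon^{-1}\delta$. The third term is therefore $\lesssim\varepsilon^{-3}\delta(1+\mathcal D)$.

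Now pair the vorticity residual with a test field $\varphi$ on $\mathbb R^3$. The result is

$$\alpha\varepsilon^{-2}\int\mathcal N(\Omega^c)\cdot\chi M^T(\varphi\circ X)\,d\xi\,ds.$$

By Sobolev's inequality, $\|\chi M^T(\varphi\circ X)\|_{H^1}\lesssim\varepsilon^{-1}\|\nabla\varphi\|_{L^2}$. The vorticity residual is thus $\lesssim|\alpha|\varepsilon^{-6}\delta(1+\mathcal D)$ in $\dot H^{-1}(\mathbb R^3)$. Since $f$ is its Biot–Savart field, the lemma follows. ∎

Split $\omega^c=\omega^I+\omega^{II}$ and $u^c=u^I+u^{II}$. Here $\omega^{II}$ corresponds to $\operatorname{curl}(\chi_1(\mathcal M\zeta,w))$, and $\omega^I$ is the explicit part.

Suppose a function $\phi$ is supported in the tube $|\xi|\le3\varepsilon^{-1/2}$ and satisfies $|\phi\circ X|\le\psi(\xi)$. Integrating first along the curve gives

$$\sup_x\int\frac{|\phi(x')|}{|x-x'|^2}\,dx'\lesssim\varepsilon\|\psi\|_{L^1\cap L^4}.$$

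We apply this to $\nabla\omega^I$, which is $\lesssim|\alpha|\varepsilon^{-3}G^{1/2}$, and to $\omega^{II}$. We get

$$\|\nabla u^I\|_\infty\lesssim|\alpha|/t,\qquad \|u^{II}\|_\infty\lesssim|\alpha|\varepsilon^{-1}N^{1/2}\mathcal D.\tag{28}$$

By (20), $\int_0^T\|u^{II}\|_\infty^2\,dt\lesssim N(R\varepsilon_*)^4$. We now fix $K$ large and $c_1$ small, so that Proposition 9 applies and

$$2\|\nabla u^I\|_\infty+\frac1t\le\frac Nt,\qquad \int_0^T\|u^{II}\|_\infty^2\,dt\le\frac N2.$$

### 7.2 Removing the residual

For $t_0>0$, let $u$ be the strong Navier–Stokes solution with $u(t_0)=u^c(t_0)\in H^1$. Put $v=u-u^c$. The energy estimate, with an integration by parts in the term containing $u^{II}$, gives

$$\frac d{dt}\|v\|_2^2+\|\nabla v\|_2^2\le\Big(\frac Nt+\|u^{II}\|_\infty^2\Big)\|v\|_2^2+t\|f\|_2^2.$$

The Gronwall factor between $t'$ and $t$ is at most $e^{N/2}(t/t')^N$. By Lemma 10,

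$$\|f(t')\|_2^2\lesssim\alpha^2\,t'^{\,6}\,(4/9)^N(t'/T)^N(1+\mathcal D^2).$$

Since $\frac49e^{1/2}<1$ and $t\le T$, the factors depending on $N$ have product at most one. Using (20), we obtain

$$\|v(t)\|_2^2+\int_{t_0}^t\|\nabla v\|_2^2\lesssim\alpha^2t^8.\tag{29}$$

Next, $\|\nabla u^c\|_2\lesssim|\alpha|/\varepsilon\le1/t$. As long as $\|\nabla v\|_2\le1$, the standard $H^1$ estimate gives

$$\frac d{dt}\|\nabla v\|_2^2+\|\Delta v\|_2^2\lesssim\big(\|\nabla u^c\|_2+\|\nabla v\|_2\big)^4\|\nabla v\|_2^2+\|f\|_2^2\lesssim t^{-4}\|\nabla v\|_2^2+\|f\|_2^2.$$

Using (29) on dyadic time intervals, we find

$$\|\nabla v(t)\|_2^2+\int_{t_0}^t\|\Delta v\|_2^2\lesssim\alpha^2t^4.\tag{30}$$

The right-hand side is small when $c_1$ is small. By continuation, $u$ exists on $[t_0,T]$, and (29) and (30) hold uniformly in $t_0$.

Let $t_0\to0$. By the Aubin–Lions lemma, a subsequence converges to a strong solution on $(0,T]$ that satisfies (29) and (30) with $t_0=0$. Strong solutions are smooth for positive times.

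### 7.3 End of the proof

Parts (a) and (d) were obtained in (7) and (11).

**Part (b).** Let $\omega^*$ be the explicit term in (4). Then $\tilde\omega=(\omega^I-\omega^*)+\omega^{II}+\operatorname{curl}v$. We have

$$j^{-1}M\Omega^a=(G+\zeta^a)e_3+j^{-1}\big(J\partial_3\mathcal M\zeta^a+\varepsilon\vartheta\zeta^aJ\xi\big).$$

The last term is of order $\varepsilon^2$, and the cutoffs cause exponentially small errors. Hence

$$|\omega^I-\omega^*|+\varepsilon|\nabla(\omega^I-\omega^*)|\lesssim|\alpha|G^{1/2}.$$

This part contributes $\lesssim\alpha^2\varepsilon^2$ to (5). By (9),

$$\|\omega^{II}\|_2^2\lesssim\alpha^2\varepsilon^{-2}N\mathcal E^2,\qquad \|\nabla\omega^{II}\|_2^2\lesssim\alpha^2\varepsilon^{-4}N\mathcal D^2.$$

By (20) and dyadic summation, $\omega^{II}$ contributes $\lesssim\alpha^2NR^2\varepsilon^2$. The term $\operatorname{curl}v$ is controlled by (30). Since $N=KR$, this proves (5).

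As $t\to0$, $\omega^*\to\alpha\delta_{\gamma_0}$ in distributions and $\tilde\omega\to0$ in $L^2$. So the initial condition holds.

**Part (c).** In this paragraph constants may depend on $\alpha$ and on an integer $i\ge1$. By (20) and (28)–(30), $\int_{t/2}^t\|u-u^I\|_\infty^2\lesssim t^2$. Also $\|u^I\|_\infty\lesssim\varepsilon^{-1}$.

Fix a small $\theta>0$. For all small $t$ there is then a time $t_1\in[(1-2\theta)t,(1-\theta)t]$ with $\|u(t_1)\|_\infty\le C\varepsilon^{-1}$, where $C$ does not depend on $\theta$. We use the smoothing estimate for bounded mild solutions [KNSS, §4]:

$$\|\nabla^iu(t_1+t')\|_\infty\le C_i\,t'^{-i/2}\|u(t_1)\|_\infty\qquad\text{for }0<t'\le c_i\|u(t_1)\|_\infty^{-2}.$$

For $\theta$ small it yields $\|\nabla^i\tilde\omega(t)\|_\infty\lesssim\varepsilon^{-2-i}$.

The bound (20) controls $W(\cdot,s)$ in $L^2(\mathbb R^2)$ uniformly in $s$. Together with (30), it shows that the mean square of $\tilde\omega$ on every ball of radius $\varepsilon$ is $\lesssim1$. The Gagliardo–Nirenberg inequality on these balls gives $\|\tilde\omega\|_\infty\lesssim\varepsilon^{-6/(2i+3)}$. Since $i$ is arbitrary, (c) follows. This completes the proof of Theorem 1. ∎

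**Proof of Corollary 2.** The norm $\|\omega_{LO}\|_2$ is comparable to $|\Gamma|/\varepsilon$. By (4), (5) and Lemma 4, the relative error is $\lesssim\varepsilon+R^{3/2}\varepsilon^2\lesssim R^{-1/2}$. The displacement formula is (7) at $\varepsilon=c/R$. ∎

## References

[BGH] J. Bedrossian, P. Germain, B. Harrop-Griffiths, *Vortex filament solutions of the Navier–Stokes equations*, Comm. Pure Appl. Math. 76 (2023); arXiv:1809.04109.

[CT] A. Callegari, L. Ting, *Motion of a curved vortex filament with decaying vortical core and axial velocity*, SIAM J. Appl. Math. 35 (1978).

[DG] M. Donati, Th. Gallay, *Fast relaxation of a viscous vortex in an external flow*, arXiv:2503.20643.

[FIV] M. A. Fontelos, M. Ispizua, L. Vega, *Evolution of viscous vortex filaments and soliton-type propagation*, arXiv:2607.21439.

[FV] M. A. Fontelos, L. Vega, *Evolution of viscous vortex filaments and desingularization of the Biot–Savart integral*, arXiv:2311.12246.

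[Ga] Th. Gallay, *Interaction of vortices in weakly viscous planar flows*, Arch. Ration. Mech. Anal. 200 (2011).

[GM] Y. Giga, T. Miyakawa, *Navier–Stokes flow in $\mathbb R^3$ with measures as initial vorticity and Morrey spaces*, Comm. Partial Differential Equations 14 (1989).

[Gr] E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).

[GS] Th. Gallay, V. Šverák, *Vanishing viscosity limit for axisymmetric vortex rings*, Invent. Math. 237 (2024); arXiv:2301.01092.

[GW] Th. Gallay, C. E. Wayne, *Global stability of vortex solutions of the two-dimensional Navier–Stokes equation*, Comm. Math. Phys. 255 (2005).

[JS] R. Jerrard, C. Seis, *On the vortex filament conjecture for Euler flows*, Arch. Ration. Mech. Anal. 224 (2017).

[KNSS] G. Koch, N. Nadirashvili, G. Seregin, V. Šverák, *Liouville theorems for the Navier–Stokes equations and applications*, Acta Math. 203 (2009).

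[LO] C. D. Levermore, M. Oliver, *Analyticity of solutions for a generalized Euler equation*, J. Differential Equations 133 (1997).

[Ma] Y. Maekawa, *Spectral properties of the linearization at the Burgers vortex in the high rotation limit*, J. Math. Fluid Mech. 13 (2011).

[Sa] P. G. Saffman, *The velocity of viscous vortex rings*, Stud. Appl. Math. 49 (1970).
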